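\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,textwidth=15cm,textheight=24cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem*{pb}{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\n}{\mathfrak n}
\newcommand{\be}{\mathbf e}
\newcommand{\bv}{\mathbf v}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}[1]{\langle #1\rangle}
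\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Atiyah conjecture for free nilpotent extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the strong Atiyah conjecture over $\C$ for the groups $F/\gamma_{c+1}(R)$, where $R$ is a normal subgroup of a free group $F$ and the class $c\ge1$ is arbitrary. Nothing is assumed about $F/R$. In particular, the group algebras of these groups have no zero divisors in characteristic $0$. We also show that von Neumann ranks do not decrease when one passes from $F/R$ to $F/\gamma_{c+1}(R)$.
\end{abstract}

\section{Introduction}

When Atiyah introduced $L^2$-Betti numbers \cite{At}, he asked which values they may take. The question has an algebraic form. A matrix $A$ over the group algebra $\C G$ defines an operator between finite sums of copies of $\ell^2(G)$, and the closure of its image has a von Neumann dimension $\rk_G(A)$, which is a real number. A torsion-free group $G$ satisfies the \emph{strong Atiyah conjecture} (over $\C$) if $\rk_G(A)$ is always an integer. This implies Kaplansky's zero divisor conjecture for $G$ in characteristic $0$; see \cite[Chapter 10]{Lu}.

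Linnell proved the conjecture for torsion-free extensions of free groups by elementary amenable groups \cite{Li}. It passes to suitable limits of such groups \cite{Sc,Ja}, and it holds for locally indicable groups \cite{JL}. Recent preprints treat torsion-free subgroups of hyperbolic groups \cite{Hyp}, and groups built from graphs of groups and finite extensions \cite{GoG}. In characteristic $2$, a torsion-free group algebra with zero divisors has been announced \cite{OAI}.

This paper is about a classical family of torsion-free groups which has one member for every presentation of every group, and every nilpotency class.

\paragraph{Free nilpotent extensions.}
Let $R$ be a normal subgroup of a free group $F$, with lower central series $R=\gamma_1(R)\supset\gamma_2(R)\supset\cdots$. The \emph{free nilpotent extension} of $L=F/R$ of class $c\geq 1$ is
\[ G=F/\gamma_{c+1}(R). \]
It maps onto $L$, and the kernel is free nilpotent of class at most $c$. The study of these groups goes back to the embedding theorems of Magnus \cite{Mag} and Shmel'kin \cite{Sh}.

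The results above apply to $G$ when $L$ is elementary amenable, residually finite, or locally indicable. When $L$ is finite, the group $G$ is virtually nilpotent, and the absence of zero divisors is a case of the theorem of Farkas and Snider \cite{FS}. As far as we know, the literature only covers $G$ under some hypothesis on $L$. We show that none is needed.

\begin{thmi}\label{main}
Let $R$ be any normal subgroup of a free group $F$, and let $c\ge1$. Then $F/\gamma_{c+1}(R)$ satisfies the strong Atiyah conjecture over $\C$.
\end{thmi}

\begin{cori}\label{zero}
Let $G=F/\gamma_{c+1}(R)$ with $c\ge1$. Then $\C G$ embeds into a division ring, and $KG$ has no zero divisors if $K$ is a field of characteristic $0$.
\end{cori}

The group $L$ may have unbounded torsion, it need not be sofic, and its own ranks may be irrational.

\paragraph{Monotonicity.}
Since $G$ and $L$ are both quotients of $F$, a matrix over $\C F$ has a rank over each of them. Part of the proof consists in comparing the two.

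\begin{thmi}\label{mono}
Every matrix $A$ over $\C F$ satisfies $\rk_{F/\gamma_{c+1}(R)}(A)\ge\rk_{F/R}(A)$.
\end{thmi}

\paragraph{Connections.}
We view $A$ as an operator on the Cayley graph of $L$, and we twist it by attaching an invertible operator to each edge.

First suppose that the edges carry independent random phases. The image of $A$ then depends rationally on any finite set of phases. Using its Pl\"ucker coordinates, we write its dimension as an integer plus the divergence of an invariant flow, and this divergence has mean $0$. The argument is related to Linnell's use of finite rank perturbations for free groups \cite{Li}, and to flux insertion in physics \cite{Os}. The flow is a slope of a Ronkin function, as in \cite{PR}.

This relies on the commutativity of the phases. When $c\ge2$, the edges carry the generators of a free nilpotent group, usually of infinite rank, and the integer gets replaced by a von Neumann dimension. We therefore attach to the edges random unipotent matrices, coming from truncations of an enveloping algebra. The resulting normalized ranks converge to an integer as the truncations grow. It remains to identify this integer with $\rk_G(A)$. No approximation theorem is available, because $L$ is arbitrary. One inequality comes from semicontinuity, and the other from a version of Theorem \ref{mono} with coefficients.

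Our method says nothing in positive characteristic, and it uses the freeness of $R/\gamma_{c+1}(R)$ in an essential way. In particular, we do not settle the following.

\begin{pb}
Let $S\subset[R,R]$ be a normal subgroup of $F$ such that $R/S$ is torsion-free nilpotent. Does $F/S$ satisfy the strong Atiyah conjecture?
\end{pb}

Section \ref{prel} collects facts about ranks and fixes notation. Random phases are studied in Section \ref{phases}, and unipotent representations of nilpotent groups in Section \ref{unip}. Theorem \ref{mono} is proved in Section \ref{secmono}, and Theorem \ref{main} in Section \ref{secmain}. We end with some examples.

\section{Preliminaries}\label{prel}

We fix $F$, $R$ and $c$, and we write $L=F/R$ and $G=F/\gamma_{c+1}(R)$.

A given matrix only involves a finitely generated free factor $F_0$ of $F$. By Kurosh's theorem $R_0=R\cap F_0$ is a free factor of $R$, hence a retract. So $F_0/\gamma_{c+1}(R_0)$ embeds into $G$, just as $F_0/R_0$ embeds into $L$. Ranks do not change when the group is enlarged. We therefore assume that $F$ has a finite basis $s_1,\dots,s_d$.

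\subsection*{Ranks}

A \emph{tracial algebra} is a von Neumann algebra $\cW$ with a faithful normal tracial state $\tau$. Examples are the group von Neumann algebra $\cN(H)$ of a group $H$, the algebra $L^\infty(\Omega)$ of a probability space, and $M_q(\C)$ with its \emph{normalized} trace. Tensor products and crossed products of tracial algebras are always completed.

The \emph{rank} $\rk(A)$ of a matrix over $\cW$ is the value of $\mathrm{Tr}\otimes\tau$ on its range projection (see \cite[Chapters 6 and 8]{Lu}). It is preserved by trace-preserving embeddings and by multiplication with invertible matrices, and
\[ |\rk(A)-\rk(B)|\le\rk(A-B). \]
A matrix over $\cW\otimes M_q(\C)$ may also be viewed as a larger matrix over $\cW$. This multiplies its rank by $q$.

The function $\rk$ is a Sylvester matrix rank function, and integer-valued Sylvester rank functions come from division rings by a theorem of Cohn and Malcolmson. We use this in the following form.

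\begin{thm}[\cite{Mal}]\label{cohn}
Let $\cA$ be a unital subalgebra of a tracial algebra. If all matrices over $\cA$ have integer rank, there is a homomorphism from $\cA$ to a division $\C$-algebra $\cD$ which preserves the ranks of all matrices.
\end{thm}

The next two lemmas are standard.

\begin{lem}[Semicontinuity]\label{semi}
Let $A_m$ and $A$ be uniformly bounded matrices of the same size, over possibly different tracial algebras. If each moment of $A_m^*A_m$ converges to the corresponding moment of $A^*A$, then $\rk(A)\le\liminf\rk(A_m)$.
\end{lem}

\begin{proof}
The spectral measures converge weakly, and the rank is the measure of the open set $(0,\infty)$.
\end{proof}

\begin{lem}[Generic rank]\label{generic}
Let $A(z)$ be a polynomial, or a Laurent polynomial, whose coefficients are matrices over $\cW$. Given $z_0$ in its domain, one has $\rk A(z)\ge\rk A(z_0)$ for all but countably many $z\in\C$.
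\end{lem}

\begin{proof}
Multiplying by a power of $z$ reduces the Laurent case to the polynomial case. The ranks of $A_0+zB(z)$ and $\left(\begin{smallmatrix}A_0&-zI\\ B(z)&I\end{smallmatrix}\right)$ differ by a constant. By induction on the degree, we may assume that $A(z_0+y)=A_0+yA_1$, with square matrices of size $n$.

Let $\cU$ be the algebra of operators affiliated to $\cW$. Let $p$ be the support projection of $A_0$, and let $A_0^+\in M_n(\cU)$ be its partial inverse, so that $A_0^+A_0=p$ and $pA_0^+=A_0^+$. Then $\rk A(z_0+y)\ge\rk(p+yT)$, with $T=A_0^+A_1p$. The difference $\rk(p)-\rk(p+yT)$ is the dimension of the eigenspace of $T$ in $p\,\cU^n$ for the eigenvalue $-1/y$. These eigenspaces are independent submodules, so only countably many have positive dimension.
\end{proof}

\subsection*{Crossed products}

An \emph{$L$-algebra} is a tracial algebra $\cW$ with a trace-preserving action of $L$. The group $F$ acts on $\cW$ through $L$, and we denote by $\cW*F$ the skew group ring, consisting of finite sums $\sum a_ww$.

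Let $P\subset R$ be a normal subgroup of $F$. A matrix $A$ over $\cW*F$ has an image over the tracial algebra $\cW\rtimes F/P$, whose rank we denote by $\rk_{F/P}(A)$. If $P$ is the union of an increasing sequence of normal subgroups $P_m$, then Lemma \ref{semi} gives
\begin{equation}\label{union}
\rk_{F/P}(A)\le\liminf \rk_{F/P_m}(A).
\end{equation}

\subsection*{Paths and connections}

Write $\bar w$ for the image of $w\in F$ in $L$. The Cayley graph of $L$ has edge set $E=L\times\{1,\dots,d\}$, with $(g,i)$ going from $g$ to $g\bar s_i$. The action of $L$ on $E$ is free.

An element $w\in F$ defines an edge path from $1$ to $\bar w$. We view this path as an element $\pa w$ of the free group $F(E)$ with basis $E$. One has $\pa{ww'}=\pa w\,(\bar w\cdot\pa{w'})$.

Let $N_j$ be the free nilpotent group of class $c$ on $j$ generators. If $\be=(e_1,\dots,e_j)$ is a tuple of distinct edges, let $\pi_\be:F(E)\to N_j$ send $e_i$ to the $i$-th generator, and all other edges to $1$.

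\begin{lem}\label{detect}
An element $w\in R$ belongs to $\gamma_{c+1}(R)$ if and only if $\pi_\be\pa w=1$ for all tuples $\be$ of length at most $c$.
\end{lem}

\begin{proof}
The map $w\mapsto\pa w$ is a homomorphism on $R$, so the condition is necessary. This homomorphism becomes an isomorphism if one kills the edges of a maximal tree. Thus $w\notin\gamma_{c+1}(R)$ implies $\pa w\notin\gamma_{c+1}(F(E))$. The leading term of $\pa w$ is then a non-zero element of degree at most $c$ in the free Lie ring on $E$. Each of its multihomogeneous components involves at most $c$ edges, and survives when all other edges are killed.
\end{proof}

\begin{dfn}
A \emph{connection} with values in an $L$-algebra $\cW$ is a family $u=(u_e)_{e\in E}$ of invertible elements of $\cW$ such that $g\cdot u_e=u_{ge}$. If $A$ is a matrix over $\C F$, we denote by $A^u$ its image under the homomorphism $\C F\to\cW*F$ sending $s_i$ to $u_{(1,i)}s_i$.
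\end{dfn}

This homomorphism sends $w$ to $\pa w(u)\,w$, where $\pa w(u)$ is obtained by substituting $u_e$ for $e$ in $\pa w$.

\section{Random phases}\label{phases}

Let $\T$ be the unit circle, and fix $h\ge0$. Give $\Omega=(\T\times[0,1]^h)^E$ the product of the uniform measures, and denote its coordinates by $t_e\in\T$ and $\sigma_{e,1},\dots,\sigma_{e,h}\in[0,1]$. Let $\cA\subset L^\infty(\Omega)\rtimes L$ be the unital algebra generated by the $\sigma_{e,j}$ and the elements $(t_{(1,i)}\bar s_i)^{\pm1}$.

\begin{prop}\label{integer}
Every matrix over $\cA$ has integer rank.
\end{prop}

The proof occupies the rest of this section. Let $A$ be a matrix over $\cA$ with $n$ rows.

We represent $ag\in L^\infty(\Omega)\rtimes L$ by the random matrix indexed by $L\times L$ whose entry at $(x,xg)$ is $x\cdot a$, all other entries being $0$. Then $A$ becomes a random matrix $A(\omega)$, with finitely many rows and columns over each vertex $x\in L$. It has the following properties.
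\begin{itemize}
\item Each row and each column has finitely many non-zero entries, and each variable occurs in finitely many entries.
\item An entry with row over $x$ and column over $y$ is a sum of terms $f(\sigma)\prod t_e^{k_e}$, where $f$ is a polynomial and $\sum k_ee$ is the $1$-chain of a path from $x$ to $y$.
\end{itemize}
Let $\cH=\ell^2(L)^n$. Let $p(\omega)$ be the projection of $\cH$ onto the closed span of the columns of $A(\omega)$, and let $Q$ be the projection onto the $n$ coordinates over the vertex $1$. Then
\begin{equation}\label{density}
\rk(A)=\int_\Omega\tr\big(Qp(\omega)\big)\,d\omega .
\end{equation}

\subsection{Pl\"ucker polynomials}

Let $\bv$ be a finite set of variables, and fix the values of all the others. Choose a finite set $J$ of columns, containing all those in which a variable of $\bv$ occurs. Let $M\subset\cH$ be the closed span of the columns not in $J$.

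The projections to $M^\perp$ of the columns in $J$ are Laurent polynomials in $\bv$, with coefficients in a finite-dimensional space. Let $W(\bv)$ be their span. The closed span of all the columns is the orthogonal sum $M\oplus W(\bv)$.

Let $r$ be the generic dimension of $W(\bv)$. Take the exterior product of $r$ generically independent projected columns, and multiply it by a rational function so that its coordinates become coprime polynomials. We call the result $\Psi(\bv)$ the \emph{Pl\"ucker polynomial} of $\bv$ (if $r=0$, it is $1$). Given $J$, it is unique up to a non-zero constant. It spans $\bigwedge^rW(\bv)$ for almost all values of $\bv$, since a non-zero polynomial vanishes on a null set.

\begin{lem}\label{pluck}
\begin{enumerate}
\item Up to a constant factor, the function $\|\Psi\|$ does not depend on $J$.
\item Suppose $t_e\in\bv$. For almost all values of the other variables of $\bv$, the polynomial $\Psi$ specializes to the Pl\"ucker polynomial of $\{t_e\}$.
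\end{enumerate}
\end{lem}

\begin{proof}
Enlarging $J$ replaces $M$ by a subspace $M'$ of finite codimension, and $W(\bv)$ by the orthogonal sum $(M\ominus M')\oplus W(\bv)$. So $\Psi$ is replaced by $\xi\wedge\Psi$, where $\xi$ spans the top exterior power of $M\ominus M'$. This proves (1).

By Gauss's lemma, the coordinates of $\Psi$ remain coprime as polynomials in $t_e$ over the field of rational functions in the other variables. Some combination of them with polynomial coefficients is therefore a non-zero polynomial in which $t_e$ does not occur. It follows that almost every specialization has coprime coordinates. For almost every specialization the generic dimension is still $r$, and (2) follows.
\end{proof}

\subsection{The flow}

Given $e\in E$ and $\omega\in\Omega$, let $\Psi$ be the Pl\"ucker polynomial of $\{t_e\}$, the other variables having the values given by $\omega$. Coprime polynomials in one variable have no common zero, so we may define
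\[ \alpha_e(\omega)=\frac{d}{d\lambda}\Big|_{\lambda=1}\log\|\Psi(\lambda t_e)\|
=\operatorname{Re}\frac{\langle t_e\Psi'(t_e),\Psi(t_e)\rangle}{\|\Psi(t_e)\|^2}, \]
where $\lambda$ is real. This does not depend on any choice, by Lemma \ref{pluck}.

\begin{lem}\label{flow}
The function $\alpha_e$ is integrable, and $\int\alpha_{ge}=\int\alpha_e$ for all $g\in L$.
\end{lem}

\begin{proof}
Choose $J$ independently of $\omega$. The columns in $J$ lie in a fixed finite-dimensional coordinate subspace $\cH_0$. Let $B$ be the square root of the compression to $\cH_0$ of the projection onto $M^\perp$. It is a Borel function of $\omega$, and up to an isometry the projected columns are the images of the columns under $B$. One computes $\Psi$ from them by Gaussian elimination and Euclid's algorithm, so $\alpha_e$ is Borel. Moreover, the degree of $\Psi$ is bounded by a number $D$ independent of $\omega$.

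Now fix all variables except $t=t_e$. Let $v$ be a standard complex Gaussian vector in the space containing the values of $\Psi$, and consider the scalar polynomial $f_v(t)=\langle\Psi(t),v\rangle$. For a given $t$, write $t\Psi'(t)=\kappa\Psi(t)+\xi$ with $\xi\perp\Psi(t)$. Then
\[ \frac{tf_v'(t)}{f_v(t)}=\kappa+\frac{\langle\xi,v\rangle}{\langle\Psi(t),v\rangle}. \]
The last term is a quotient of independent centered complex Gaussian variables, so it is integrable with mean $0$. Thus $\alpha_e=\operatorname{Re}\kappa$ is the mean over $v$ of $\operatorname{Re}(tf_v'/f_v)$.

The function $\operatorname{Re}(tf_v'/f_v)$ is the sum, over the roots $\zeta$ of $f_v$, of
\[ \operatorname{Re}\frac t{t-\zeta}=\frac12+\frac{1-|\zeta|^2}{2|t-\zeta|^2}. \]
Each of these has norm at most $1$ in $L^1(\T)$. We deduce that $\int|\alpha_e|\,dt_e\le D$, so $\alpha_e$ is integrable. The last assertion holds because the construction is equivariant and the measure is invariant.
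\end{proof}

\subsection{Integrality}

\begin{proof}[Proof of Proposition \ref{integer}]
Put $\epsilon_e=1$ if $e$ leaves the vertex $1$, and $\epsilon_e=-1$ if $e$ enters it. Put $\epsilon_e=0$ for loops and for all other edges. We claim that
\[ m(\omega)=\tr\big(Qp(\omega)\big)-\sum_e\epsilon_e\alpha_e(\omega) \]
is almost everywhere equal to a constant integer. This suffices by \eqref{density}, since Lemma \ref{flow} gives
\[ \int\sum_e\epsilon_e\alpha_e=\sum_{i=1}^d\int\big(\alpha_{(1,i)}-\alpha_{(\bar s_i^{-1},i)}\big)=0. \]

Let $\bv$ be any finite set of variables containing $t_e$ for every edge $e$ incident to $1$, and fix the other variables. Include in $J$ all columns with a non-zero entry in a row over $1$. Then $Q$ vanishes on $M$. So $Q$ commutes with the projection onto $M^\perp$, and $\tr(Qp)=\tr(Qp_W)$, where $p_W$ is the projection onto $W(\bv)$.

For $\lambda\in\C^*$, denote by $\lambda\cdot\bv$ the result of replacing each $t_e$ by $\lambda^{\epsilon_e}t_e$. By the description of the entries of $A(\omega)$, this substitution multiplies the rows over $1$ by $\lambda$, and the columns over $1$ by $\lambda^{-1}$. Hence $W(\lambda\cdot\bv)=U_\lambda W(\bv)$, where $U_\lambda=\lambda Q+(1-Q)$.

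For fixed $\lambda$, the polynomials $\Psi(\lambda\cdot\bv)$ and $(\bigwedge^rU_\lambda)\Psi(\bv)$ generically span the same line, and both have coprime coordinates. They therefore differ by a constant. Compare one non-zero coefficient, in a basis of eigenvectors of $Q$. This shows that, for some integer $m_0$ independent of $\lambda$,
\[ \Psi(\lambda\cdot\bv)=\lambda^{-m_0}\,\big({\textstyle\bigwedge^r}U_\lambda\big)\Psi(\bv). \]

We take the logarithm of the norm, and differentiate with respect to real $\lambda$ at $\lambda=1$. For almost all values of $\bv$, the left side gives $\sum\epsilon_e\alpha_e$ by Lemma \ref{pluck}. The right side gives $-m_0+\tr(Qp_W)$, as one sees by writing $\Psi(\bv)$ as a multiple of the exterior product of an orthonormal basis of $W(\bv)$.

Thus $m=m_0$ for almost all values of $\bv$. This shows that $m$ is almost everywhere an integer, and that up to a null set it does not depend on the variables of $\bv$. Since $\bv$ may be arbitrarily large, $m$ is constant by Kolmogorov's zero-one law.
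\end{proof}

\section{Unipotent representations}\label{unip}

In this section $N$ is a finitely generated free nilpotent group of class $c$. We compare its regular representation with certain finite-dimensional ones.

\subsection{Truncations}

The following facts are classical (see \cite{Je}). Let $\n$ be the free nilpotent real Lie algebra of class $c$ on the same number of generators. It is graded by \emph{weight}, the generators having weight $1$. Fix a Hall basis $X_1,\dots,X_h$. The complex enveloping algebra of $\n$ has the basis $X^a=X_1^{a_1}\cdots X_h^{a_h}$, for $a\in\N^h$, and we denote by $\hat U$ its completion for the weight.

The exponentials of the generators generate a copy of $N$, which is a cocompact lattice in the Lie group $\exp\n\subset\hat U$. The elements of $N$ are linearly independent in $\hat U$. The basic commutators $b_j\in N$ have the form $1+X_j$ plus terms of higher weight.

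Let $U_k$ be the quotient of $\hat U$ by the terms of weight at least $k$, and let $\rho_k$ be the action of $\hat U$ on $U_k$ by left multiplication. The dimension $q_k$ of $U_k$ is the cardinality of the set $\Delta_k\subset\N^h$ of exponents of weight less than $k$. The sets $\Delta_k$ form a F\o lner sequence in $\Z^h$.

The \emph{dilation} $\delta_z$ multiplies terms of weight $\nu$ by $z^\nu$. For real $z\neq0$ it is an automorphism of $\n$ and of $\exp\n$. For $g\in\exp\n$ the matrix $\rho_k(\delta_zg)$ is polynomial in $z$, and
\begin{equation}\label{dil}
\rho_k(\delta_zg)=\delta_z\,\rho_k(g)\,\delta_z^{-1}\quad(z\ne0),\qquad\rho_k(\delta_0g)=1.
\end{equation}

Order $\N^h$ by increasing weight, then by \emph{decreasing} length $\sum a_j$, then lexicographically. This order is invariant under translation, and each $\Delta_k$ is an initial segment. The \emph{leading exponent} of a non-zero series is the least exponent occurring in it. The product $X^aX^b$ equals $X^{a+b}$ plus terms of the same weight and smaller length. So leading exponents add under multiplication.

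If $\cD$ is a $\C$-algebra, we write $\hat U_\cD$ for the ring of series $\sum d_aX^a$ with coefficients $d_a\in\cD$ commuting with the $X_j$.

\begin{lem}\label{hilbert}
Let $\cD$ be a division $\C$-algebra, and let $B$ be a matrix over $\hat U_\cD$. Then $\frac1{q_k}\operatorname{rank}_\cD\rho_k(B)$ converges to an integer as $k\to\infty$.
\end{lem}

\begin{proof}
The columns of $B$ generate a right submodule $I\subset(\hat U_\cD)^n$. Order the positions $(a,i)\in\N^h\times\{1,\dots,n\}$ first by $a$, then by $i$. Let $\Lambda_i$ be the set of $a$ such that $(a,i)$ is the leading position of an element of $I$. Multiplying on the right by monomials shows that $\Lambda_i+\N^h\subset\Lambda_i$.

The image of $\rho_k(B)$ is the truncation of $I$, so its dimension is $\sum_i|\Lambda_i\cap\Delta_k|$. The ratio $|\Lambda_i\cap\Delta_k|/q_k$ is $0$ if $\Lambda_i$ is empty, and tends to $1$ otherwise.
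\end{proof}

\subsection{Comparison with the regular representation}

We use two known results.
\begin{itemize}
\item The group $N$, being residually finite and amenable, has a F\o lner sequence consisting of transversals of normal subgroups of finite index \cite{We}.
\item Given a F\o lner sequence in $\Z^h$ and $\eta>0$, one can select finitely many of its terms with the following property. Every sufficiently invariant finite set $\Delta$ contains translates of these terms whose union has at least $(1-\eta)|\Delta|$ elements, and whose cardinalities add up to at most $(1+\eta)|\Delta|$. This is the quasi-tiling theorem of \cite{OW}.
\end{itemize}
The next lemma is in the spirit of Elek's linear version of quasi-tilings \cite{El}.

\begin{lem}\label{model}
Let $S\subset N$ be a finite set containing $1$, and let $\eps>0$. For every large $k$ there are transversals $\Phi_1,\dots,\Phi_m$ of normal subgroups of finite index, and a linear isomorphism $T:\bigoplus_i\C\Phi_i\to U_k$, such that for all $s\in S$:
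\begin{enumerate}
\item $\sum_i|s\Phi_i\setminus\Phi_i|\le\eps q_k$;
\item the image of $\beta(s)-T^{-1}\rho_k(s)T$ has dimension at most $\eps q_k$.
\end{enumerate}
Here $\beta(s)$ preserves each summand $\C\Phi_i$, and sends $\phi\in\Phi_i$ to $s\phi$ if $s\phi\in\Phi_i$, to $0$ otherwise.
\end{lem}

\begin{proof}
For a finite set $\Phi\subset N$, let $\Lambda(\Phi)$ be the set of leading exponents of non-zero elements of $\C\Phi$. It has $|\Phi|$ elements. Left multiplication by $b_j-1$ sends the span of $\Phi\cap b_j^{-1}\Phi$ into $\C\Phi$, and adds the $j$-th basis vector to leading exponents. So, when $\Phi$ runs through a F\o lner sequence of transversals, $\Lambda(\Phi)$ runs through a F\o lner sequence of $\Z^h$.

Fix $\eta>0$, and only keep transversals with $|s\Phi\setminus\Phi|\le\eta|\Phi|$ for all $s\in S$. For large $k$, quasi-tile $\Delta_k$ by sets $\Lambda(\Phi_i)+a_i$. Define $T_0:\bigoplus\C\Phi_i\to U_k$ by sending $\phi\in\Phi_i$ to $\phi X^{a_i}$.

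Here we need $a_i\in\N^h$. The tiles have finitely many shapes, so those with $a_i\notin\N^h$ lie within bounded distance of the boundary of $\Delta_k$. We may assume that no tile is repeated, and then they have total size $o(q_k)$. We discard them.

Every point of a remaining tile is the leading exponent of an element of the image of $T_0$. So this image has dimension at least $(1-2\eta)q_k$, while the source has dimension at most $(1+\eta)q_k$. Moreover $T_0\beta(s)$ and $\rho_k(s)T_0$ agree on each $\phi\in\Phi_i$ such that $s\phi\in\Phi_i$.

Now remove some $\Phi_i$, and add copies of the transversal $\{1\}$, so that $\sum|\Phi_i|=q_k$. This affects $O(\eta q_k)$ dimensions. We can then make $T_0$ invertible by adding a map whose image has dimension $O(\eta q_k)$. Both assertions hold if $\eta$ is small enough.
\end{proof}

\begin{rem}\label{two}
The elements $\beta(s)$ belong to $\cB=\bigoplus_i\operatorname{End}(\C\Phi_i)\subset M_{q_k}(\C)$, and $\beta(1)=1$. The algebra $\cB$ has a second trace-preserving embedding, in which $\beta(s)$ is close to $s$.

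Indeed, let $Y$ be the disjoint union of the finite quotients of $N$ corresponding to the $\Phi_i$, with base points $y_i$ and the uniform measure. Send the matrix unit indexed by $\phi,\psi\in\Phi_i$ to $\phi\,1_{y_i}\psi^{-1}\in L^\infty(Y)\rtimes N$. Then $\beta(s)$ goes to $s1_Z$, where $Z\subset Y$ has measure at least $1-\eps$. Thus
\[ \rk\big(s-\beta(s)\big)\le\eps\ \text{ in }L^\infty(Y)\rtimes N,\qquad
\rk\big(\beta(s)-T^{-1}\rho_k(s)T\big)\le\eps\ \text{ in }M_{q_k}(\C). \]
\end{rem}

\begin{cor}\label{compare}
Let $B=\sum_{s\in S}B_s\otimes s$ be a matrix over $\cW\otimes\cN(N)$, with $S$ finite. View $\rho_k(B)=\sum B_s\otimes\rho_k(s)$ as a matrix over $\cW\otimes M_{q_k}(\C)$. Then:
\begin{enumerate}
\item $\rk\rho_k(B)$ converges to $\rk(B)$;
\item $\rk\rho_k(B)\le\rk(B)$ for every $k$.
\end{enumerate}
\end{cor}

\begin{proof}
By Remark \ref{two}, for large $k$ both $\rk(B)$ and $\rk\rho_k(B)$ are within $O(\eps)$ of the rank of $\sum B_s\otimes\beta(s)$. This proves (1).

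For (2), fix $k$ and apply Lemma \ref{model} with a large index $l$. Then
\[ \rk\rho_k(B)\le\rk\sum B_s\otimes\rho_k(s)\otimes\rho_l(s)\le\rk\sum B_s\otimes\rho_k(s)\otimes\beta(s)+O(\eps). \]
The first inequality follows from \eqref{dil} and Lemma \ref{semi}, by dilating the last factor and letting $z\to0$. The last matrix is conjugate to $\sum B_s\otimes1\otimes\beta(s)$, by the block diagonal matrix with blocks $\rho_k(\phi)$. Its rank is therefore $\rk(B)+O(\eps)$.
\end{proof}

\section{Monotonicity}\label{secmono}

Throughout this section, $\cW$ is an $L$-algebra and $A=\sum a_ww$ is a matrix over $\cW*F$. Theorem \ref{mono} is the case $\cW=\C$ of the following.

\begin{prop}\label{propmono}
One has $\rk_G(A)\ge\rk_L(A)$.
\end{prop}

We deduce this from a statement about restricted wreath products $N\wr L=N^{(L)}\rtimes L$, which is proved afterwards.

\begin{lem}\label{wreath}
Let $N$ be a finitely generated free nilpotent group, and let $\psi:F\to N\wr L$ be a homomorphism lifting $F\to L$. For every normal subgroup $P$ of $F$ contained in $R$,
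\[ \rk_{F/(P\cap\ker\psi)}(A)\ge\rk_{F/P}(A). \]
\end{lem}

\begin{proof}[Proof of Proposition \ref{propmono}]
Let $P_j$ be the set of $w\in R$ such that $\pi_\be\pa w=1$ for all tuples $\be$ of length at most $j$. Then $P_0=R$, and $P_c=\gamma_{c+1}(R)$ by Lemma \ref{detect}. It suffices to show that $\rk_{F/P_j}(A)\ge\rk_{F/P_{j-1}}(A)$ for $j\ge1$.

The group $L$ acts freely on tuples of length $j$. Let $\be_1,\be_2,\dots$ represent the orbits. Each $\be_i$ defines a homomorphism
\[ \psi_i:F\to N_j\wr L,\qquad w\mapsto\big((\pi_{g\be_i}\pa w)_{g\in L},\ \bar w\big), \]
and $P_j=P_{j-1}\cap\bigcap_i\ker\psi_i$. In particular, $P_j$ is normal in $F$. Consider
\[ P^{(m)}=P_{j-1}\cap\bigcap_{i>m}\ker\psi_i . \]
Applying Lemma \ref{wreath} $m$ times gives $\rk_{F/P_j}(A)\ge\rk_{F/P^{(m)}}(A)$.

Let $w\in P_{j-1}$. If some edge of a $j$-tuple $\be$ does not occur in $\pa w$, then $\pi_\be\pa w$ is computed by a shorter tuple, so it is trivial. Thus $\pi_\be\pa w\neq1$ for only finitely many $j$-tuples, and $w\in P^{(m)}$ for large $m$. This shows that $P_{j-1}$ is the increasing union of the $P^{(m)}$, and we conclude by \eqref{union}.
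\end{proof}

\begin{rem}
The order in which the orbits are used matters. Adding them one after the other would produce groups converging to $F/P_j$, and semicontinuity would go in the wrong direction.
\end{rem}

\begin{proof}[Proof of Lemma \ref{wreath}]
Write $H=F/P$ and $\psi(w)=((n_{w,g})_{g\in L},\bar w)$. Let $S\subset N$ be the finite set consisting of $1$ and the $n_{w,g}$ with $a_w\ne0$.

Suppose we are given a tracial algebra $\cM$, and a map $\theta:S\to\cM$ with $\theta(1)=1$. We define
\[ A_\theta=\sum_w\Big(a_w\otimes\bigotimes_{g\in L}\theta(n_{w,g})\Big)\,w, \]
a matrix over $(\cW\otimes\cM^{\otimes L})\rtimes H$, where $H$ permutes the factors through $L$. Its rank does not change if we embed $\cM$ into a larger tracial algebra. There is a constant $C$, depending only on $A$ and $\psi$, such that
\begin{equation}\label{lip}
|\rk A_\theta-\rk A_{\theta'}|\le C\max_{s\in S}\rk\big(\theta(s)-\theta'(s)\big).
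\end{equation}

If $\theta$ is constantly $1$, then $\rk A_\theta=\rk_H(A)$. If $\theta$ is the inclusion into $\cN(N)$, then $\rk A_\theta=\rk_{F/(P\cap\ker\psi)}(A)$, because $F/(P\cap\ker\psi)$ embeds into $N^{(L)}\rtimes H$.

\emph{We claim that, when $\cM=M_q(\C)$, conjugating $\theta$ by an element $x\in GL_q(\C)$ does not change $\rk A_\theta$.} This needs a proof, since infinitely many tensor factors are conjugated. We use a form of Weyl's unitary trick.

If $x$ is unitary, conjugation in all factors is a trace-preserving automorphism commuting with $H$, and the claim is clear. Next let $x=\operatorname{diag}(z,1,\dots,1)$. The matrix $A_{x\theta x^{-1}}$ is a Laurent polynomial in $z$, and its rank only depends on $|z|$ by the unitary case. Every circle is uncountable, so Lemma \ref{generic} shows that the rank is the same for all $z\ne0$. These two types of matrices generate $GL_q(\C)$, and the claim is proved.

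Now apply Lemma \ref{model}, and set $\theta_z(s)=T^{-1}\rho_k(\delta_zs)T$. By Remark \ref{two} and \eqref{lip},
\[ \rk_{F/(P\cap\ker\psi)}(A)\ge\rk A_\beta-C\eps\ge\rk A_{\theta_1}-2C\eps . \]
By \eqref{dil} and the claim, $\rk A_{\theta_z}=\rk A_{\theta_1}$ for all $z\ne0$. Letting $z\to0$, Lemma \ref{semi} gives $\rk A_{\theta_1}\ge\rk A_{\theta_0}=\rk_H(A)$. The lemma follows since $\eps$ is arbitrary.
\end{proof}

\section{Ranks over free nilpotent extensions}\label{secmain}

Let $A$ be a matrix over $\C F$. We show that $\rk_G(A)$ is an integer. We use the notation of Section \ref{unip} for the group $N=N_c$, and we identify $\n$ with $\mathbb R^h$ by means of the basis $X_1,\dots,X_h$.

\subsection{Unipotent connections}

Let $\mu$ be a compactly supported probability measure on $\n$. Let $\Omega_\mu=(\T\times\n)^E$, with independent coordinates $t_e$ uniform in $\T$ and $\sigma_e$ of law $\mu$. We define
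\[ r_k(\mu)=\rk_L(A^u),\qquad\text{where }u_e=t_e\,\rho_k(\exp\sigma_e)\in L^\infty(\Omega_\mu)\otimes M_{q_k}(\C). \]
Let $\mu_0$ be the uniform measure on $[0,1]^h$.

\begin{lem}\label{limit}
\begin{enumerate}
\item The sequence $r_k(\mu_0)$ converges to an integer $r$.
\item One has $r_k(\mu)\le r_k(\mu_0)$ for all $\mu$ and $k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cA$ be the algebra of Section \ref{phases}. By Proposition \ref{integer} and Theorem \ref{cohn}, it has a rank-preserving homomorphism to a division algebra $\cD$. Consider the homomorphism
\[ \C F\to\hat U_\cA,\qquad s_i\mapsto\exp\Big(\sum_j\sigma_{(1,i),j}X_j\Big)\,t_{(1,i)}\bar s_i . \]
Let $B$ be the resulting image of $A$ over $\hat U_\cD$. Then $r_k(\mu_0)=\frac1{q_k}\operatorname{rank}_\cD\rho_k(B)$, so (1) follows from Lemma \ref{hilbert}.

For (2), we first note that $r_k$ is Lipschitz for the total variation distance. Indeed, two laws at distance $\eps$ may be coupled, independently on each edge, so that the two values of $\sigma_e$ agree with probability $1-\eps$. The two matrices then differ by a matrix of rank $O(\eps)$.

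Now take independent variables $\sigma_e$ of law $\mu_0$ and $\sigma'_e$ of law $\mu$, and use the connection
\[ u_e(z)=t_e\,\rho_k\big(\exp((1-z)\sigma_e+z\sigma'_e)\big). \]
Both $u_e(z)$ and its inverse are polynomial in $z$, hence so is $A^{u(z)}$. For real $z$ its rank is $r_k(\nu_z)$, where $\nu_z$ is the law of $(1-z)\sigma_e+z\sigma'_e$. By Lemma \ref{generic} with $z_0=1$, there are arbitrarily small $z>0$ such that $r_k(\nu_z)\ge r_k(\mu)$. Since $\sigma'_e$ is bounded, $\nu_z$ converges to $\mu_0$ in total variation as $z\to0$. This proves (2).
\end{proof}

\subsection{Discrete connections}

Since $N$ is cocompact in $\exp\n$, the lattices $\delta_{1/m}(N)$ become dense as $m\to\infty$. We may therefore choose finitely supported probability measures $\mu_m$ on $\log N$, for $m\ge1$, whose dilates $(\delta_{1/m})_*\mu_m$ have uniformly bounded supports and converge weakly to $\mu_0$. We define
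\[ r(\mu_m)=\rk_L(A^v),\qquad\text{where }v_e=t_e\exp\sigma_e\in L^\infty(\Omega_{\mu_m})\otimes\cN(N). \]
Here $\exp\sigma_e\in N$ is viewed as a unitary element of $\cN(N)$, on which $L$ acts trivially.

\begin{lem}\label{discrete}
The sequence $r(\mu_m)$ converges to $\rk_G(A)$.
\end{lem}

\begin{proof}
Write $\cW_m=L^\infty(\Omega_{\mu_m})\otimes\cN(N)$. The $v_e$ generate a nilpotent group of class at most $c$, so $\pa w(v)=1$ for $w\in\gamma_{c+1}(R)$.

It follows that the unitary elements $\pa w(v)\,w$ of $\cW_m\rtimes G$ define a representation of $G$, in which non-trivial elements have trace $0$. They generate a copy of $\cN(G)$, so $\rk_G(A^v)=\rk_G(A)$. Proposition \ref{propmono} gives
\[ r(\mu_m)\le\rk_G(A). \]

For the opposite inequality, consider the trace of $\pa w(v)\,\bar w$ in $\cW_m\rtimes L$. It is $0$ if $w\notin R$, and $1$ if $w\in\gamma_{c+1}(R)$. For the remaining $w$, its modulus is at most the probability that $\pa w$ takes the value $1$ on the elements $\exp\sigma_e$.

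This is a polynomial condition on finitely many $\sigma_e$, and it is invariant under dilations. It is not always satisfied, by Lemma \ref{detect} and because $N_j\subset N$ for $j\le c$. It thus defines a closed set which is null for the product of copies of $\mu_0$, so its probability tends to $0$ as $m\to\infty$.

The traces therefore converge to the trace of $\cN(G)$, and Lemma \ref{semi} gives $\rk_G(A)\le\liminf r(\mu_m)$.
\end{proof}

\subsection{Integrality}

\begin{proof}[Proof of Theorem \ref{main}]
We show that $\rk_G(A)$ is the integer $r$ of Lemma \ref{limit}.

Since $\mu_m$ has finite support, the matrix defining $r(\mu_m)$ is a finite sum $\sum B_s\otimes s$, with $s\in N$ and $B_s$ a matrix over $L^\infty(\Omega_{\mu_m})\rtimes L$. Its image under $\rho_k$ is the matrix defining $r_k(\mu_m)$. So Corollary \ref{compare} applies.

Its first assertion and Lemma \ref{limit} give
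\[ r(\mu_m)=\lim_k r_k(\mu_m)\le\lim_kr_k(\mu_0)=r. \]
Thus $\rk_G(A)\le r$ by Lemma \ref{discrete}.

Conversely, fix $k$. By \eqref{dil}, dilating $\mu_m$ does not change $r_k(\mu_m)$. Using successively Lemma \ref{semi}, the second assertion of Corollary \ref{compare}, and Lemma \ref{discrete}, we get
\[ r_k(\mu_0)\le\liminf_m r_k(\mu_m)\le\lim_mr(\mu_m)=\rk_G(A). \]
Letting $k\to\infty$ gives $r\le\rk_G(A)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{zero}]
A non-zero element of $\C G$ has positive rank, so the homomorphism $\C G\to\cD$ given by Theorem \ref{cohn} is injective. A relation $ab=0$ in $KG$ only involves a finitely generated subfield of $K$, and such a field embeds into $\C$.
\end{proof}

\section{Examples}

\subsection{Product varieties}

Let $\mathfrak V$ be any variety of groups, and let $\mathfrak N_c$ be the variety of nilpotent groups of class at most $c$. The free groups of the product variety $\mathfrak N_c\mathfrak V$ are the groups $F/\gamma_{c+1}(R)$, with $R$ the verbal subgroup defined by $\mathfrak V$. They all satisfy the strong Atiyah conjecture.

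For instance, let $F$ have rank at least $2$, and let $R$ be generated by all $n$-th powers, with $n\ge665$ odd. Then $G$ satisfies a law, so it has no non-abelian free subgroup. It is not amenable, because the free Burnside group $F/R$ is not \cite{Ad}.

\subsection{$L^2$-Betti numbers}

Let $X$ be a finite connected complex, and let $\hat X\to X$ be a regular covering whose deck group embeds into some $F/\gamma_{c+1}(R)$. The $L^2$-Betti number of $\hat X$ in degree $i$ is the number of $i$-cells of $X$, minus the ranks of two boundary matrices. It is therefore an integer.

\end{document}
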